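\documentclass[oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Buildings and Absolute Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the translation lengths of the isometric actions of $SL(K)=\bigcup SL_n(K)$ on arbitrary CAT(0) spaces, for every field $K$. In characteristic zero, we require the signed permutation matrices to have a bounded orbit. These lengths are exactly those of the $L^2$-integrals of Bruhat-Tits buildings and symmetric spaces over absolute values. This gives a converse to the functoriality of buildings.
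\end{abstract}
\maketitle

\section{Introduction}

An absolute value on a field $K$ attaches a space of non-positive curvature to $SL_n(K)$. This space is a symmetric space if the absolute value is archimedean, the vectorial Tits building if it is trivial, and a Bruhat-Tits building otherwise.

Cornut's memoir \cite{Co} places the three cases in one formalism, in which the vectorial building operates on each of these spaces. Extending the work of Goldman and Iwahori \cite{GI}, it also realizes the Bruhat-Tits building of an unramified group as a space of norms on a fiber functor. Pointed buildings are therefore functorial in the group, a property first studied by Landvogt \cite{La}. Ziegler \cite{Zi} later characterized the norms which occur, for discrete valuations.

All these constructions begin with an absolute value. One may ask whether they have to. Suppose that we are only given CAT(0) spaces
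\[
X_2\hookrightarrow X_3\hookrightarrow X_4\hookrightarrow\cdots
\]
with compatible isometric actions of the abstract groups $SL_n(K)$, and compatible base points fixed by the signed permutation matrices. Any functorial theory of pointed buildings supplies such a sequence. We put no topology on $K$, and assume nothing on the dimension, the local compactness or the apartments of the $X_n$'s. Is the geometry still governed by absolute values?

We show that it is, as far as translation lengths are concerned. If $K$ is countable, there is a measure $\mu$ on a family of absolute values $|-|_\omega$ of $\overline K$ such that
\[
\ell(g)^2=\int\ \sum_{i=1}^n\big(\log|\lambda_i|_\omega\big)^2\,d\mu(\omega)
\]
for every $n$ and every $g\in SL_n(K)$ with eigenvalues $\lambda_1,\dots,\lambda_n$. The integrand is the squared translation length of $g$ in the building or symmetric space at $\omega$. Theorem~\ref{thm:main} gives the statement for all fields, and shows that every convergent integral of this form occurs. In positive characteristic no base point is needed. If $X_2$ is a tree or a CAT($-1$) space, a single absolute value suffices.

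There are several classical ways of recovering a valued field from a group or a space. The theorem of Borel and Tits \cite{BT} allows any infinite field, but the target is an algebraic group. The superrigidity theorems of Margulis \cite{Ma}, Monod \cite{Mo} and Caprace and Monod \cite{CM} concern locally compact groups and their lattices, so that the relevant local fields are known in advance. Leeb \cite{Le} recognizes buildings and symmetric spaces from their boundaries, among locally compact and geodesically complete spaces. Ye \cite{Ye} proves vanishing theorems for general length functions on linear groups. We know of no earlier classification in which both the field and the CAT(0) space are arbitrary. In shape, our result is closest to Thoma's description of the characters of the infinite symmetric group \cite{Th}. Its parameters are the square integrable analogues of the adelic curves of Chen and Moriwaki \cite{ChM} and of the lattice valuations of Ben Yaacov, Destic, Hrushovski and Szachniewicz \cite{BDHS}.

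In section~2, we state the theorem, derive its consequences and construct the examples. Section~3 collects what we need on the cone $C$ over the Tits boundary of a CAT(0) space. We use the additive notation of \cite{Co} for this cone and for its operation on the space.

Section~4 is the core of the paper. We show that the flats of $C$ which behave like the standard apartment of a vectorial building form a Hilbert space. The root groups order this space, and their commutation relations force the order to be a lattice. It is thus a space $L^2(\Omega)$, and this is where the measure comes from. The diagonal matrices define a homomorphism $v:K^\times\to L^2(\Omega)$.

In section~5, we prove that $v$ satisfies a triangle inequality. In positive characteristic, we use the Frobenius map. In characteristic zero, we first minimize displacements, by an argument inspired by Monod's splitting theorem \cite{Mo}. We then combine Enflo's inequality for cubes \cite{En} with the binomial trick of valuation theory \cite{Ar}. Section~6 completes the proof.

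The method has limits, to which we return at the end. It uses all the $SL_n$'s at once, and it does not produce an isometric copy of an affine building inside the given space.

\section{The main theorem}

\subsection{}\label{sub:notation}
Let $K$ be a field with algebraic closure $\overline K$. The group $G=SL(K)$ is the union of the $SL_n(K)$'s. It acts on finitely supported sequences $(x_1,x_2,\dots)$. For $i\neq j$, let $u_{ij}(a)=1+aE_{ij}$ be the elementary matrices, $U_{ij}$ the group that they form, and $G_{ij}$ the group generated by $U_{ij}$ and $U_{ji}$. We denote by $T\subset M$ the groups of diagonal and monomial matrices in $G$, and by $W\subset M$ the group of those whose nonzero entries are $\pm1$.

All actions on metric spaces are isometric. The translation length of an isometry $g$ is
\[
\ell(g)=\lim_{n\to\infty}\tfrac1n\,d(x,g^nx).
\]
It does not depend on $x$, is invariant under conjugation, and is at most $d(x,gx)$. A Hadamard space is a complete CAT(0) space.

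\subsection{}
We write $f^+=\sup(f,0)$ for a real valued function $f$.

\begin{defn}
An \emph{$L^2$-absolute value} on a field $F$ consists of a measure space $\Omega$ and a homomorphism $v:F^\times\to L^2(\Omega,\R)$ such that, whenever $a$, $b$ and $a+b$ are nonzero,
\begin{equation}\label{eq:triangle}
v(a+b)\leq\sup\big(v(a),v(b)\big)+\kappa .
\end{equation}
Here $\kappa=v(2)^+$ in characteristic zero, and $\kappa=0$ otherwise.
\end{defn}

\begin{lem}\label{lem:pointwise}
If $F$ is countable, then for almost every $\omega\in\Omega$, the map $a\mapsto v(a)(\omega)$ is a positive multiple of the logarithm of an absolute value on $F$.
\end{lem}

\begin{proof}
Outside a null set, this map is a homomorphism satisfying \eqref{eq:triangle}. If $\kappa(\omega)=0$, its exponential is an ultrametric absolute value, possibly trivial. Otherwise, rescale it so that $\kappa(\omega)=\log2$. Its exponential then satisfies $|a+b|\leq2\max(|a|,|b|)$, which implies the triangle inequality \cite[Chapter 1]{Ar}.
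\end{proof}

The positive factors may be absorbed in the measure. The lemma thus turns the next theorem into the formula of the introduction.

\subsection{}
For an $L^2$-absolute value $v$ on $\overline K$ and $g\in SL_n(K)$ with eigenvalues $\lambda_1,\dots,\lambda_n$, set
\[
\ell_v(g)^2=\|v(\lambda_1)\|^2+\cdots+\|v(\lambda_n)\|^2 .
\]
This does not depend on $n$. When $\Omega$ is a point and $v=\log|-|$, it only depends on the restriction of $|-|$ to the field generated by the entries of $g$. We may therefore use the same notation for an absolute value on $K$.

\begin{thm}\label{thm:main}
Let $SL(K)$ act on a CAT(0) space $X$. If $K$ has characteristic zero, assume that $W$ has a bounded orbit in $X$. Then there is an $L^2$-absolute value $v$ on $\overline K$ such that
\[
\ell(g)=\ell_v(g)\qquad\text{for every }g\in SL(K).
\]
Conversely, every such $\ell_v$ is the translation length of an action of $SL(K)$ on a Hadamard space in which $W$ fixes a point.
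\end{thm}

\subsection{}
Let $(X_n)_{n\geq2}$ be CAT(0) spaces with actions of $SL_n(K)$ and equivariant isometric embeddings $X_n\hookrightarrow X_{n+1}$. In characteristic zero, suppose that they have compatible base points fixed by $W\cap SL_n(K)$. Applying the theorem to $\bigcup X_n$ gives:

\begin{cor}\label{cor:functor}
There is an $L^2$-absolute value $v$ on $\overline K$ with the following property. Let $\tau:H\to SL_n$ be any morphism of algebraic $K$-groups, and let $Y$ be an $H(K)$-space with a $\tau$-equivariant isometric embedding in $X_n$. Then every $h\in H(K)$ has translation length $\ell_v(\tau(h))$ on $Y$.
\end{cor}

Note that $H$ may be anisotropic.

\begin{cor}
Suppose moreover that the Tits cone of the completion of $X_2$ contains no flat of dimension greater than $r$. Then there are $s\leq r$ absolute values $v_1,\dots,v_s$ on $K$ and constants $c_i>0$ such that $\ell^2=\sum c_i\,\ell_{v_i}^2$ on every $SL_n(K)$.
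\end{cor}

\begin{proof}
We have $\ell(\diag(a,a^{-1}))^2=2\|v(a)\|^2$. By lemma~\ref{lem:drift} below, $v(K^\times)$ thus spans a space of dimension at most $r$. So $\omega\mapsto v(-)(\omega)$ defines a measurable map from $\Omega$ to a space of homomorphisms $K^\times\to\R$ of dimension at most $r$. Each inequality \eqref{eq:triangle} is a closed condition, and therefore holds on the essential range of this map. As in lemma~\ref{lem:pointwise}, this range consists of positive multiples of logarithms of absolute values. By the approximation theorem, inequivalent non-trivial absolute values have linearly independent logarithms. The range therefore lies on at most $r$ half-lines, and the integral defining $\ell_v^2$ is a sum of at most $r$ terms.
\end{proof}

\subsection{The examples}
We now prove the converse part of theorem~\ref{thm:main}. Let first $F$ be an algebraically closed field with an absolute value. Consider the space of splittable norms on $F^n$, or the space of Hermitian norms on $\mathbb C^n$ in the archimedean case. It is a CAT(0) space, see \cite[Chapter 6]{Co} and \cite[II.10]{BH}. The standard norm $o$ is fixed by $W$, and
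\[
d(o,go)^2=\textstyle\sum_i\big(\log\sigma_i(g)\big)^2,
\]
where $\sigma_1(g)\cdots\sigma_k(g)$ is the operator norm of $\Lambda^kg$. These spaces embed in one another as $n$ grows. By the spectral radius formula, $\ell(g)^2=\sum_i(\log|\lambda_i|)^2$.

Let now $v$ be an $L^2$-absolute value on $\overline K$ and $S$ a finite subset of $G$. Choose a countable algebraically closed subfield $F\subset\overline K$ with $S\subset SL(F)$. By lemma~\ref{lem:pointwise}, almost every $\omega$ defines a rescaled space as above, with displacement function $\delta_\omega(g)=d(o,go)$. The function $\omega\mapsto\delta_\omega(g)$ is measurable. It is bounded by a constant multiple of $\kappa+\sup_a v(a)^+$, where $a$ runs through the nonzero entries of $g$ and $g^{-1}$. Let $\delta(g)$ be its $L^2$-norm, which does not depend on $F$.

On $S$, the function $\delta^2$ is a limit of finite positive combinations of the $\delta_\omega^2$'s. Such a combination is the squared displacement function of a finite product of rescaled spaces. Taking an ultralimit over these approximations and over $S$, we obtain a Hadamard $G$-space with a point $o$ such that $d(o,go)=\delta(g)$ for all $g\in G$. This point is fixed by $W$. Finally $\delta_\omega(g^n)/n\leq\delta_\omega(g)$, so that $\ell=\ell_v$ by dominated convergence.

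\section{The Tits cone}

Our reference for this section is \cite{BH}.

\subsection{}
By a \emph{cone}, we mean the Euclidean cone $C$ over a complete CAT(1) space, called its link. It is a Hadamard space with apex $0$. Set $|x|=d(0,x)$ and
\[
\sca xy=\tfrac12\big(|x|^2+|y|^2-d(x,y)^2\big)=|x|\,|y|\cos\angle(x,y).
\]
Let $x+y$ be twice the midpoint of $x$ and $y$. This addition need not be associative. The map $x\mapsto x+y$ is $1$-Lipschitz, and
\[
|x+y|^2=|x|^2+|y|^2+2\sca xy,\qquad \sca x{y+z}\geq\sca xy+\sca xz .
\]
The last inequality says that $\sca x-$ is concave, being a negative multiple of a Busemann function.

In any CAT(0) space, the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides. In a cone, this reads
\begin{equation}\label{eq:quad}
\big|\sca xy-\sca x{y'}-\sca{x'}y+\sca{x'}{y'}\big|\leq\tfrac12\big(d(x,x')^2+d(y,y')^2\big).
\end{equation}

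\subsection{}\label{sub:proj}
Groups acting on a cone are assumed to fix its apex. The fixed point set $C^U$ of such a group $U$ is a closed convex subcone, so it is stable under addition. Let $P_U:C\to C^U$ be the nearest point projection. For $x\in C$ and $y\in C^U$,
\begin{gather}
\sca x{P_Ux}=|P_Ux|^2=|x|^2-d(x,P_Ux)^2,\label{eq:proj1}\\
d(x,y)^2\geq d(x,P_Ux)^2+d(P_Ux,y)^2.\label{eq:proj2}
\end{gather}
By \eqref{eq:proj2}, $P_{U_n}x\to P_Ux$ whenever $U$ is the increasing union of the $U_n$'s.

\emph{The map $P_U$ preserves every $U$-stable closed convex subset $D$.} Indeed if $x\in D$, the projection of $P_Ux$ on $D$ is fixed by $U$ and is no farther from $x$ than $P_Ux$.

\subsection{}\label{sub:lines}
A \emph{line} in $C$ is a pair of points, written $\pm z$, such that $|z|=|-z|$ and $d(z,-z)=2|z|$. Note that $z$ does not determine $-z$. We have $\sca xz+\sca x{-z}\leq0$ for all $x\in C$. Equality holds exactly when $x$ and the line lie in a flat half-plane, i.e.\ on the parallel set of the line. By \cite[II.2.14]{BH}, this set is a closed convex subcone, which splits as
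\[
\R z\times z^\perp,\qquad z^\perp=\{x\in C:\sca xz=\sca x{-z}=0\}.
\]
Sums in this product are computed coordinatewise. If $U$ fixes $\pm z$, then $P_U(sz,x)=(sz,P_Ux)$ for $s\in\R$ and $x\in z^\perp$.

Two lines are \emph{orthogonal} if the four scalar products between them vanish. Consider a family of lines, each of which lies in the parallel set of every other, for instance a family of pairwise orthogonal lines. Splitting them off one at a time, we see that their closed convex hull is a Hilbert space.

\subsection{}\label{sub:fold}
Let $c\neq0$ in $C$. The completed tangent cone of $C$ at $c$ is a product $\R\times C'$, where $\R$ is the radial direction and $C'$ is a cone \cite[II.3.19]{BH}. Sending $x$ to the initial velocity of the geodesic $s\mapsto c+sx$, we obtain a map
\[
C\longrightarrow\R\times C',\qquad x\longmapsto\big(\sca xc/|c|,\ \pi(x)\big).
\]
It is $1$-Lipschitz and equivariant for the stabilizer of $c$. It is isometric on every flat convex subcone containing $c$.

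\subsection{}
Let $X$ be a Hadamard space. Its \emph{Tits cone} $C$ is the cone over $\partial X$ with the angular metric \cite[II.9.13]{BH}. For $x\in X$ and $\xi\in C$, let $x+\xi$ be the point at distance $|\xi|$ from $x$ on the ray which points to $\xi$. The map $x\mapsto x+\xi$ is $1$-Lipschitz, and by \cite[II.9.8]{BH},
\begin{equation}\label{eq:tits}
d(x+n\xi,x+n\eta)=n\,d(\xi,\eta)+o(n).
\end{equation}
In particular, $d(x+\xi,g(x+\xi))\leq d(x,gx)$ for every isometry $g$ which fixes $\xi$.

\begin{lem}\label{lem:assoc}
For $\xi,\eta\in C$, we have $d\big((x+n\eta)+n\xi,\ x+n(\eta+\xi)\big)=o(n)$.
\end{lem}

\begin{proof}
Fix $R>1$. Let $q_n$ and $\zeta_R$ be the points at fraction $1/R$ on the segments $[x+n\eta,x+Rn\xi]$ of $X$ and $[\eta,R\xi]$ of $C$. By convexity, $q_n$ is within $n|\eta|/R$ of $(x+n\eta)+n\xi$. By \eqref{eq:tits} and the CAT(0) inequality, $d(q_n,x+n\zeta_R)=o(n)$. Finally $\zeta_R\to\eta+\xi$ as $R\to\infty$.
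\end{proof}

\subsection{}
By a theorem of Karlsson and Margulis \cite[Theorem 2.1]{KM}, every isometry $g$ of $X$ has a \emph{drift}: a unique point $\vec g\in C$ such that $d(g^nx,x+n\vec g)=o(n)$. We have $|\vec g\,|=\ell(g)$, and the drift of $hgh^{-1}$ is $h\vec g$.

\begin{lem}\label{lem:drift}
$(1)$ For $\xi\in C$, the map $g\mapsto\sca{\vec g}\xi$ is a homomorphism on the stabilizer of $\xi$. $(2)$ On a commutative group of isometries, $g\mapsto\vec g$ is a homomorphism to a Hilbert space isometrically embedded in $C$.
\end{lem}

\begin{proof}
$(1)$ Set $\beta(y)=|\xi|\lim_{R\to\infty}\big(R|\xi|-d(y,x+R\xi)\big)$. This is a multiple of a Busemann function, so $g\mapsto\beta(gx)$ is a homomorphism on the stabilizer of $\xi$. The comparison angle at $x$ between $x+n\eta$ and $x+R\xi$ tends to $\angle(\eta,\xi)$ as $n,R\to\infty$ \cite[II.9.8]{BH}. Thus $\beta(x+n\eta)=n\sca\eta\xi+o(n)$, and $\beta(gx)=\lim\beta(g^nx)/n=\sca{\vec g}\xi$.

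$(2)$ A commutative group fixes the drifts of all its elements. By $(1)$, $\sca{\vec g}{\vec h}$ is a positive semi-definite bi-additive form on it. The non-negative rational multiples of the drifts are therefore isometric to a dense subset of the associated Hilbert space, and $C$ is complete.
\end{proof}

\section{The lattice of apartments}

In this section, $G=SL(K)$ acts on a Hadamard space $X$ with Tits cone $C$. We make no assumption on $W$. Let $V=\ell^2$, with its standard basis $(e_i)$. The group $M$ acts on $V$ by permuting this basis.

\begin{defn}
An \emph{apartment} of $C$ is a map $f:V\to C$ with $f(0)=0$, which multiplies distances by a constant $\|f\|\geq0$ and satisfies:
\begin{itemize}
\item[$(M)$] $f$ is $M$-equivariant.
\item[$(F)$] $G_{ij}$ fixes $f(\xi)$ whenever $\xi_i=\xi_j$.
\item[$(O)$] $\sca y{f(e_i-e_j)}\geq0$ for all $i\neq j$ and every $y\in C$ fixed by $G_{ij}$.
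\end{itemize}
We denote by $\LL$ the set of apartments, and write $f_i=f(e_i)$.
\end{defn}

The main result of this section is the following theorem.

\begin{thm}\label{thm:lattice}
The set $\LL$ is a Hilbert space under pointwise addition. With the order
\[
f\geq0\iff U_{12}\text{ fixes }f_1,
\]
it is isomorphic to the ordered Hilbert space $L^2(\Omega)$, for some measure space $\Omega$. There is a homomorphism $v:K^\times\to\LL$ such that for every $t=\diag(a_1,a_2,\dots)$ in $T$,
\begin{equation}\label{eq:torus}
\vec t=\textstyle\sum_iv(a_i)_i\qquad\text{and}\qquad\ell(t)^2=\sum_i\|v(a_i)\|^2 .
\end{equation}
\end{thm}

\subsection{Flatness}
If $f$ is an apartment, so is $-f:\xi\mapsto f(-\xi)$, and each $\pm f_i$ is a line.

\begin{prop}\label{prop:flat}
The closed convex hull $\EE$ of the images of all apartments is a Hilbert space. Moreover $\sca{f'_i}{f_j}=0$ for all $f,f'\in\LL$ and $i\neq j$.
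\end{prop}

\begin{proof}
Set $b(\xi,\chi)=\sca{f'(\xi)}{f(\chi)}$. If $\xi_i=\xi_j$, then $(F)$, $(O)$ and concavity give
\[
b\big(\xi,\chi+s(e_i-e_j)\big)\geq b(\xi,\chi)
\]
for all $\chi\in V$ and $s\in\R$. Since this also applies to $-s$, it is an equality. The same holds with the two variables exchanged.

Let $1_N=e_1+\cdots+e_N$. The vectors $e_i-e_j$ which are orthogonal to $1_N$ span a dense subspace of $1_N^\perp$. So $b(1_N,\chi)$ only depends on the scalar product $1_N\cdot\chi$. For $N=1$, this gives our second claim. In general, for $s\geq0$,
\[
1_N\cdot\chi=\pm s\quad\Longrightarrow\quad b(1_N,\chi)=s\,b(1_N,\pm e_1)=s\,b(e_1,\pm e_1).
\]
Now apply \eqref{eq:quad} to $f'(1_{N+1})$, $f'(1_N)$, $f(\chi)$ and $f(\chi')$, where
\[
\chi=\sqrt N\,e_{N+1}\qquad\text{and}\qquad\chi'=\chi-1_N/\sqrt N .
\]
We obtain
\[
\sqrt N\,\big|b(e_1,e_1)+b(e_1,-e_1)\big|\leq\tfrac12\big(\|f\|^2+\|f'\|^2\big).
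\]
Since $N$ is arbitrary, $f'_1$ lies in the parallel set of $\pm f_1$. The same holds for $-f'$ and for every index. Thus each line $\pm f'_i$ lies in the parallel set of each line $\pm f_j$, and we conclude by \ref{sub:lines}.
\end{proof}

Apartments are thus linear maps $V\to\EE$. Their axioms are stable under sums, real multiples and limits. Therefore $\LL$ is a Hilbert space, with $\sca f{f'}=\sca{f_1}{f'_1}$, and $\{f\geq0\}$ is a closed convex cone in it.

\begin{lem}\label{lem:criterion}
A finite sum $\sum_kf^{(k)}_k$ with $f^{(k)}\in\LL$ is fixed by $U_{ij}$ if and only if $f^{(i)}-f^{(j)}\geq0$.
\end{lem}

\begin{proof}
By $(F)$, the difference between this sum and $(f^{(i)}-f^{(j)})_i$ is fixed by $G_{ij}$, and so is its opposite in $\EE$. Now use $(M)$.
\end{proof}

\subsection{Rows and columns}
Let $L_i\subset G$ be the common stabilizer of the $i$-th coordinate axis and of the hyperplane $H_i=\{x_i=0\}$. It is generated by $T$ and the $G_{jk}$'s with $j,k\neq i$. Every element of $G$ belongs to $L_i$ for all large $i$. For a set of indices $J$ not containing $i$, consider the commutative groups
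\[
R_{i,J}=\langle U_{ij}:j\in J\rangle\qquad\text{and}\qquad R'_{i,J}=\langle U_{ji}:j\in J\rangle .
\]
For $i=1$ and $J=\{2,3,\dots\}$, we denote them by $R$ and $R'$, and we set $P=P_R$ and $P'=P_{R'}$.

In this subsection only, $C$ may be any cone with an action of $G$. A point $z$ fixed by $L_1$ has well-defined translates $z_i=mz$, where $m\in M$ takes the index $1$ to $i$. A \emph{coordinate line} is a line $\pm z$ fixed by $L_1$ such that $\pm z_1$ and $\pm z_2$ are orthogonal. For instance, $\pm f_1$ is a coordinate line for every apartment $f$.

\begin{lem}\label{lem:tail}
Let $\pm z$ be a coordinate line.
\begin{enumerate}
\item The point $Pz$ is fixed by $L_1$, and equals $P_{R_{1,J}}z$ for every infinite $J$.
\item If a line $\pm w$ is orthogonal to $\pm z$ and fixed by $L_k$ for some $k\neq1$, then $Pz\in w^\perp$.
\end{enumerate}
The same holds for $P'$ and $R'_{1,J}$.
\end{lem}

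\begin{proof}
The group $L_1$ fixes $z$ and normalizes $R$, so it fixes $Pz$. For finite $J$, the distance from $z$ to the fixed points of $R_{1,J}$ only depends on the cardinality of $J$. By \ref{sub:proj}, it is thus the same for all infinite $J$, which proves $(1)$. For $(2)$, choose an infinite $J$ not containing $k$. Then $R_{1,J}\subset L_k$ preserves $w^\perp$, which contains $z$.
\end{proof}

\begin{prop}\label{prop:bessel}
For a coordinate line $\pm z$ with $|z|=1$, set $\sigma(z)=|Pz|^2+|P'z|^2$. Then $\sigma(z)\leq1$. If $\sigma(z)=1$, then $\sca{Pz}{P'z}\leq0$.
\end{prop}

\begin{proof}
Put $y=Pz$ and $y'=P'z$. Let $D_n$ be the closed convex hull of $\{y'_k:k\geq n\}$, and let $c$ be the point of $D_2$ which is closest to $0$. By symmetry under $M$, all the $D_n$'s are at the same distance from $0$. So $c$ belongs to all of them, and it is therefore fixed by $G$. We have
\[
\sca c{y'}=\sca c{y'_2}\geq|c|^2 .
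\]
By lemma~\ref{lem:tail}, applied at the index $k$, each $y'_k$ with $k\geq2$ lies in $z^\perp$. Thus $c$ lies in $z^\perp$, and also in $z_2^\perp$.

We first show that
\begin{equation}\label{eq:bessel1}
\sigma(z)-1\leq2\sca y{y'}\leq2|c|.
\end{equation}
Let $p=|y|$, $q=|y'|$ and $s=\sqrt{(1-p^2)(1-q^2)}$. By \eqref{eq:proj1} and the triangle inequality for angles, $\sca y{y'}\geq pq(pq-s)$. This is at least $\frac12(p^2q^2-s^2)=\frac12(\sigma(z)-1)$, which gives the first inequality.

For the second one, note that $y'$ is fixed by the stabilizer $L_1R'$ of $H_1$. We may thus set $y'(gH_1)=gy'$ for $g\in G$, and then $y'(H_k)=y'_k$. For $k\geq2$, let $H'_k=\{x_1+x_k=0\}$. Since $H'_k=u_{1k}(-1)H_1$ and $U_{1k}$ fixes $y$, we have $\sca y{y'(H'_k)}=\sca y{y'}$. By concavity, $\sca y{y'}\leq\sca yt\leq|t|$ for every $t$ in the convex hull of $y'(H'_2),\dots,y'(H'_n)$. This hull is the image of the convex hull of $y'_2,\dots,y'_n$ under $\prod_{k=2}^nu_{k1}(-1)$. Letting $n$ grow, we get $\sca y{y'}\leq|c|$.

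Let now $\Sigma\leq2$ be the supremum of $\sigma$ over all unit coordinate lines in all cones with an action of $G$. We claim that
\begin{equation}\label{eq:bessel2}
\sigma(z)+|c|^2\leq\Sigma .
\end{equation}
We may assume that $c\neq0$. Let $\pi:C\to C'$ be the $G$-equivariant map of \ref{sub:fold}. The points $\pm z_1$, $\pm z_2$ and $c$ span a flat half-space $\R^2\times\R_+$. So $\pi(\pm z)$ is a unit coordinate line of $C'$. The points $\pi y$ and $\pi y'$ are fixed by $R$ and $R'$ respectively, and
\[
d(\pi z,\pi y)\leq d(z,y),\qquad d(\pi z,\pi y')^2\leq d(z,y')^2-|c|^2 .
\]
Thus $\sigma(\pi z)\geq\sigma(z)+|c|^2$ by \eqref{eq:proj1}, which proves \eqref{eq:bessel2}.

Along a sequence of coordinate lines with $\sigma\to\Sigma$, we have $|c|\to0$ by \eqref{eq:bessel2}. Therefore $\Sigma\leq1$ by \eqref{eq:bessel1}. Finally if $\sigma(z)=1$, then $c=0$ by \eqref{eq:bessel2}, and $\sca y{y'}\leq0$ by \eqref{eq:bessel1}.
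\end{proof}

\subsection{Positive and negative parts}
We return to the Tits cone of $X$.

\begin{prop}\label{prop:moreau}
For every $f\in\LL$, there are orthogonal elements $f^+,f^-\geq0$ in $\LL$ such that
\[
f=f^+-f^-,\qquad Pf_1=f^+_1\qquad\text{and}\qquad P'f_1=-f^-_1 .
\]
\end{prop}

\begin{proof}
We may assume that $\|f\|=1$. Set $\pm z=\pm f_1$, $J=\{3,4,\dots\}$ and
\[
y=Pz,\qquad y'=P'z,\qquad\bar y=P'(-z),\qquad\bar y'=P(-z).
\]

\emph{Step 1: the point $y+(-z)$ is fixed by $R$.} The group $R_{1,J}$ fixes $\pm f_2$. By \ref{sub:lines} and lemma~\ref{lem:tail},
\begin{equation}\label{eq:step}
P_{R_{1,J}}(f_1+f_2)=y+f_2 .
\end{equation}
Since $U_{12}$ commutes with $R_{1,J}$ and fixes $f_1+f_2$, it fixes $y+f_2$. It also fixes $-f_1-f_2$. Adding these two points in $\R f_2\times f_2^\perp$, we find that it fixes $y+(-z)$. The latter point is also fixed by $L_1$, and therefore by $R$.

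\emph{Step 2: $(y,\bar y)$ and $(y',\bar y')$ are orthogonal lines.} The point of step~1 is within $|y|$ of $-z$. Thus $|y|^2+|\bar y'|^2\geq1$ by \eqref{eq:proj1}. Exchanging rows and columns, $y'+(-z)$ is fixed by $R'$ and $|y'|^2+|\bar y|^2\geq1$. On the other hand, $\sigma(z)\leq1$ and $\sigma(-z)\leq1$ by proposition~\ref{prop:bessel}. These four inequalities are therefore equalities. It follows that
\[
\bar y'=y+(-z),\qquad\bar y=y'+(-z),\qquad|y|=|\bar y|=\cos\theta,\qquad|y'|=|\bar y'|=\sin\theta
\]
for some $\theta\in[0,\frac\pi2]$. If $\theta=0$, the proposition holds with $(f^+,f^-)=(f,0)$. If $\theta=\frac\pi2$, it holds with $(0,-f)$. Assume that $0<\theta<\frac\pi2$, and work in the link of $C$.

We have $\angle(z,y)=\theta$ and $\angle(z,y')=\frac\pi2-\theta$, while $\angle(y,y')\geq\frac\pi2$ by proposition~\ref{prop:bessel}. So $[y,y']$ is a geodesic of length $\frac\pi2$ through $z$, and $z=y+y'$. Likewise $[\bar y',\bar y]$ is a geodesic of length $\frac\pi2$ through $-z$, and $-z=\bar y+\bar y'$.

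Taking norms in $\bar y'=y+(-z)$ gives $\angle(y,-z)=\pi-\theta$. Thus $[y,-z]$ is a geodesic through $\bar y'$, and $\angle(y,\bar y')=\frac\pi2$. The geodesics $[y,-z]$ and $[\bar y',\bar y]$ overlap along the non-trivial segment $[\bar y',-z]$. Their union is a local geodesic of length $\pi$, hence a geodesic \cite[II.1.4]{BH}. So $(y,\bar y)$ is a line. Symmetrically, $\angle(y',\bar y)=\frac\pi2$ and $(y',\bar y')$ is a line. From now on we write $\bar y=-y$ and $\bar y'=-y'$.

\emph{Step 3: definition of $f^\pm$.} By lemma~\ref{lem:tail}, the lines $\pm y$ and $\pm y'$ are fixed by $L_1$ and orthogonal to $\pm f_2$. By the same lemma at the index $2$, they are orthogonal to $\pm y_2$ and $\pm y'_2$. All the lines $\pm y_i$ and $\pm y'_i$ are thus pairwise orthogonal. In the Hilbert space which they span, we set
\[
f^+(\xi)=\textstyle\sum\xi_iy_i\qquad\text{and}\qquad f^-(\xi)=-\sum\xi_iy'_i .
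\]
These maps multiply distances by $\cos\theta$ and $\sin\theta$, they satisfy $(M)$, and $f=f^+-f^-$. It remains to check $(F)$ and $(O)$ for $f^+$.

\emph{Step 4: the axiom $(F)$.} The group $G_{12}$ fixes $\pm y_k$ for $k\geq3$, so it suffices to show that it fixes $\pm(y_1+y_2)$. Let $Q=R_{1,J}R_{2,J}$. In addition to \eqref{eq:step}, we have $P_{R_{2,J}}(y_1+f_2)=y_1+y_2$, because $R_{2,J}$ fixes $\pm y_1$. Each of these two projections moves its argument by $\sin\theta$. Using \eqref{eq:proj2} twice, we see that every point of $C^Q$ is at distance at least $\sqrt2\sin\theta$ from $f_1+f_2$. But $y_1+y_2$ belongs to $C^Q$ and lies at exactly this distance. Therefore
\[
y_1+y_2=P_Q(f_1+f_2).
\]
Since $G_{12}$ normalizes $Q$ and fixes $f_1+f_2$, it fixes $y_1+y_2$. The same argument, with columns and $-f$, applies to $-y_1-y_2$.

\emph{Step 5: the axiom $(O)$.} Set $a=y_1-y_2$ and $b=y'_1-y'_2$, so that $a+b=f(e_1-e_2)$. By definition of $\pm y$ and $\pm y'$, the element $u=u_{12}(1)$ fixes $a$ and $-b$, while $u'=u_{21}(-1)$ fixes $b$. The matrix $uu'u$ is monomial and takes $b$ to $-b$. So $u'$ takes the pair $(b,ub)$ to $(b,-b)$, and $(b,ub)$ is a line. Moreover $\sca a{ub}=\sca ab=0$. By \ref{sub:lines}, $a$ is the midpoint of $a+b$ and $u(a+b)=a+ub$. If $t\in C$ is fixed by $G_{12}$, concavity now gives $\sca ta\geq\sca t{a+b}\geq0$.
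\end{proof}

In particular, $f^+$ is the point of the cone $\{h\geq0\}$ which is closest to $f$. If $a\geq0$, then $R'$ fixes $-a_1$ by lemma~\ref{lem:criterion}, so that $(-a)^+=0$. It follows that
\begin{equation}\label{eq:acute}
a,b\geq0\quad\Longrightarrow\quad\sca ab\geq0,
\end{equation}
and that $\geq$ is indeed a partial order on $\LL$.

\subsection{The lattice property}

\begin{prop}\label{prop:sup}
For every $f\in\LL$, $f^+$ is the least upper bound of $f$ and $0$.
\end{prop}

\begin{proof}
It is an upper bound. Let $b$ be another one, and set $a=b-f$, so that $a,b\geq0$. We have to show that $b-f^+=a-f^-$ is positive. Let $J=\{3,\dots,N\}$ and
\[
\lambda=a_1+a_3+\cdots+a_N,\qquad\xi=f_1+\lambda=b_1+a_3+\cdots+a_N .
\]
By lemma~\ref{lem:criterion}, $\xi$ is fixed by $R'_{2,J\cup\{1\}}$. This group contains $U_{12}$ and is normalized by $R'_{1,J}$. So the projection $P_N$ on the fixed points of $R'_{1,J}$ takes $\xi$ to a point fixed by $U_{12}$. Since $R'_{1,J}$ fixes the line $\pm\lambda$, this point is $P_Nf_1+\lambda$ by \ref{sub:lines}. Therefore
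\[
(P_Nf_1+\lambda)+(-a_3-\cdots-a_N)
\]
is also fixed by $U_{12}$. Addition being $1$-Lipschitz, it is within $d(P_Nf_1,P'f_1)$ of $(a-f^-)_1$. This distance tends to $0$ as $N\to\infty$, so $U_{12}$ fixes $(a-f^-)_1$.
\end{proof}

Thus $\LL$ is a vector lattice. By \eqref{eq:acute} its norm is monotone on positive elements, and $\|f^++f^-\|=\|f\|$. So it is a Banach lattice. If $\inf(a,b)=0$, then $a=(a-b)^+$ and $b=(a-b)^-$, whence $\|a+b\|^2=\|a\|^2+\|b\|^2$. A Banach lattice with this last property is isometric and order isomorphic to some $L^2(\Omega)$ \cite[Theorem 1.b.2]{LT}.

\subsection{Proof of theorem~\ref{thm:lattice}}
It remains to construct $v$. Let $\Lambda\subset V$ be the group generated by the $e_i-e_j$'s. For $a\in K^\times$ and $\lambda\in\Lambda$, let $v(a)(\lambda)$ be the drift of $\diag(a^{\lambda_1},a^{\lambda_2},\dots)$. By lemma~\ref{lem:drift}, $\sca{v(a)(\lambda)}{v(a)(\lambda')}$ is a bi-additive form on $\Lambda$. Being invariant under permutations, it is a multiple of the standard one. Since $\mathbb Q\Lambda$ is dense in $V$, the map $v(a)$ extends to a map $V\to C$ which multiplies distances by a constant.

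The axioms $(M)$ and $(F)$ hold on $\mathbb Q\Lambda$ by equivariance of the drift, and thus on $V$ by continuity. The point $v(a)(e_i-e_j)$ is the drift of an element $h\in G_{ij}$ which is conjugate to $h^{-1}$ in $G_{ij}$. If $G_{ij}$ fixes $y$, then $\sca{\vec h}y=0$ by lemma~\ref{lem:drift}, which gives $(O)$. So $v(a)$ belongs to $\LL$. By the same lemma, $v$ is a homomorphism and $\vec t=\sum v(a_i)_i$. The formula for $\ell(t)$ now follows from proposition~\ref{prop:flat}.\qed

\subsection{}
The following consequence explains our terminology. It will not be used below.

\begin{cor}\label{cor:vectorial}
Every nonzero $f\geq0$ in $\LL$ defines, for each $n$, an $SL_n(K)$-equivariant embedding of the vectorial Tits building of $SL_n$ in $C$, which multiplies distances by $\|f\|$.
\end{cor}

\begin{proof}
Let $\xi\in\R^n$ have sum zero. By lemma~\ref{lem:criterion}, $f(\xi)$ is fixed by $T$ and by the $U_{ij}$'s with $\xi_i\geq\xi_j$, thus by the parabolic subgroup of $\xi$. Together with $(M)$, this shows that $g\xi\mapsto gf(\xi)$ is well-defined on the building. Any two points of the building lie in a common apartment.
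\end{proof}

\section{The triangle inequality}

We keep the notation of section~4, and turn to the inequality \eqref{eq:triangle}.

\subsection{}
The order on $\LL$ is related to displacements in $X$ as follows.

\begin{lem}\label{lem:growth}
Let $x\in X$, $z\in\LL$, $c\in K^\times$ and $p_n=x+nz_1$. The sequence $\frac1nd(p_n,u_{12}(c^n)p_n)$ converges, and its limit is zero if and only if $v(c)\leq z$.
\end{lem}

\begin{proof}
Set $t=\diag(c,1,c^{-1})$ and $u=u_{12}(1)$, so that $u_{12}(c^n)=t^nut^{-n}$. Since $t$ fixes $z_1$, we have $t^{-n}p_n=t^{-n}x+nz_1$. By lemma~\ref{lem:assoc}, this is within $o(n)$ of $x+n\xi$, where
\[
\xi=z_1-\vec t=(z-v(c))_1+v(c)_3 .
\]
By \eqref{eq:tits}, our sequence converges to $d(\xi,u\xi)$. As $T$ fixes $\xi$, this vanishes if and only if $U_{12}$ fixes $\xi$. We conclude by lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Positive characteristic}\label{sub:charp}
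Suppose that $K$ has characteristic $p>0$, and let $z=\sup(v(a),v(b))$. When $n$ is a power of $p$,
\[
u_{12}\big((a+b)^n\big)=u_{12}(a^n)\,u_{12}(b^n).
\]
By lemma~\ref{lem:growth}, both factors move $p_n$ by $o(n)$. So does their product, and $v(a+b)\leq z$ by the same lemma.

\subsection{Minimal base points}
For the rest of this section, $K$ has characteristic zero and $W$ has a bounded orbit in $X$. The binomial formula now has $n+1$ terms, and we cannot afford an error $o(n)$ for each of them. We therefore improve the space.

\begin{prop}\label{prop:minimal}
There is a Hadamard $G$-space with the same translation lengths as $X$, containing a point $x$ fixed by $W$ such that for all $t\in T$ and every $\xi$ fixed by $t$ in its Tits cone,
\begin{equation}\label{eq:exact}
t(x+\xi)=x+(\xi+\vec t\,).
\end{equation}
\end{prop}

\begin{proof}
The circumcenter $x_0$ of a bounded orbit is fixed by $W$. Let $\Gamma=\bigcup GL_n(K)$ act on $X$ through $g\mapsto\det(g)^{-1}\oplus g$. This does not change $\ell$ on $G$, and $x_0$ is fixed by the group $\widetilde W$ of all signed permutation matrices. Let $\mathscr S$ be the set of functions $\delta:\Gamma\to\R_+$ such that
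\begin{itemize}
\item $\delta(g)=d(x,gx)$ for some point $x$ fixed by $\widetilde W$ in some Hadamard $\Gamma$-space,
\item $\ell(g)\leq\delta(g)\leq d(x_0,gx_0)$ for all $g\in\Gamma$.
\end{itemize}
The second condition, applied to the powers of $g$, shows that any such space has translation length $\ell$. Taking ultralimits, we see that $\mathscr S$ is compact for pointwise convergence. By Zorn's lemma, it has a minimal element $\delta$ for the pointwise order. Replace $X$ by a space in which $\delta$ is realized at a point $x$.

Let $t=\diag(a,1,1,\dots)$. We claim that $\delta(t^2)=2\delta(t)$. Fix $N$, and let $s$ be the diagonal matrix with entries $a$ at the indices $2,\dots,N$ and $1$ elsewhere. Let $m'$ and $m_N$ be the midpoints of $[x,sx]$ and $[x,stx]$.

Let $\iota:\Gamma\to\Gamma$ be the reindexing by the increasing bijection onto $\{1,N+1,N+2,\dots\}$. Then $\iota(t)=t$. Moreover $\iota(g)$ commutes with $s$ and is conjugate to $g$ under $\widetilde W$. By convexity, the function $g\mapsto d(m',\iota(g)m')$ is at most $\delta$. It belongs to $\mathscr S$, so it equals $\delta$. In particular,
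\[
d(m',tm')=\delta(t)\qquad\text{and}\qquad d(m',t^2m')=\delta(t^2).
\]
By convexity again, $d(m',m_N)$ and $d(m_N,tm')$ are at most $\frac12\delta(t)$. Thus $m_N$ is the midpoint of $[m',tm']$, and $tm_N$ is the midpoint of $[tm',t^2m']$. It follows that
\[
d(m_N,tm_N)\leq\tfrac12\delta(t^2).
\]
On the other hand, $st$ commutes with $GL_N(K)$, so that $d(m_N,gm_N)\leq\delta(g)$ for $g\in GL_N(K)$. An ultralimit of the pointed spaces $(X,m_N)$ therefore defines an element of $\mathscr S$ which is at most $\delta$. By minimality it equals $\delta$. Thus $\delta(t)\leq\frac12\delta(t^2)$, which proves our claim.

Applying the claim to the powers of $a$, we get $\delta(t)=\ell(t)$. By conjugation, this holds for all diagonal matrices with a single entry different from $1$.

Now \eqref{eq:exact} holds for any isometry $t$ with $d(x,tx)=\ell(t)$ and any $\xi$ fixed by $t$. Indeed the displacement of $t$ does not increase along the ray from $x$ to $\xi$, so this ray lies in the minimal set of $t$. If $\ell(t)=0$, the ray is fixed. Otherwise, the minimal set is a product $\R\times Y$ on which $t$ translates the first factor \cite[II.6.8]{BH}, and the formula is clear. In particular, if two commuting isometries $t$ and $t'$ attain their translation lengths at $x$, then $tt'x=x+(\vec t+\vec{t'})$. By lemma~\ref{lem:drift}, $tt'$ also attains its translation length at $x$. So does therefore every element of $T$.
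\end{proof}

\subsection{}
Replace $X$ by the space of proposition~\ref{prop:minimal}, and let $\LL$ and $v$ refer to this new space. The $u_{ij}(1)$'s are conjugate under $W$, so they all move $x$ by the same distance $D$.

We need Enflo's inequality \cite{En}: for any map from the cube $\{0,1\}^N$ to a CAT(0) space, the sum of the squared lengths of the $2^{N-1}$ diagonals is at most the sum of the squared lengths of the $N2^{N-1}$ edges. It follows by induction on $N$ from the case of a quadrilateral.

\begin{lem}\label{lem:sum}
Let $z\in\LL$ and $p=x+z_1$. If $b_1,\dots,b_N\in K^\times$ satisfy $v(b_j)\leq z$, then
\[
d\big(p,\ u_{12}(b_1+\cdots+b_N)\,p\big)\leq4D\sqrt N .
\]
\end{lem}

\begin{proof}
Set $g_j=u_{1,j+2}(b_j)$ and $h_j=u_{j+2,2}(1)$. Since $h_j$ fixes $z_1$, it moves $p$ by at most $D$. Next, $g_j=t\,u_{1,j+2}(1)\,t^{-1}$ with $t=\diag(b_j,b_j^{-1})$. By \eqref{eq:exact},
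\[
t^{-1}p=x+\xi\qquad\text{with}\qquad\xi=(z-v(b_j))_1+v(b_j)_2 .
\]
By lemma~\ref{lem:criterion}, $U_{1,j+2}$ fixes $\xi$. So $g_j$ also moves $p$ by at most $D$.

The $g_j$'s commute. Let $g$ be their product, and consider the cube $\epsilon\mapsto\prod g_j^{\epsilon_j}\cdot p$. Its edges have length at most $D$. Its diagonals have lengths $d(p,\prod g_j^{\pm1}\cdot p)$. These are all equal to $d(p,gp)$, since the signs can be changed by conjugation with diagonal elements of $W$, which fix $p$. Thus $d(p,gp)\leq D\sqrt N$ by Enflo's inequality. The same bound holds for the product $h$ of the $h_j$'s. Finally,
\[
ghg^{-1}h^{-1}=u_{12}(b_1+\cdots+b_N).\qedhere
\]
\end{proof}

\subsection{}\label{sub:char0}
Lemmas~\ref{lem:growth} and~\ref{lem:sum} give the following rule: \emph{if for every $n$, $c^n$ is a sum of $O(n)$ elements $b\in K^\times$ with $v(b)\leq nz$, then $v(c)\leq z$.}

Let $m$ be a positive integer. In base $2$, $m^n$ is a sum of $O(n)$ terms $2^j$ with $0\leq j\leq n\log_2m$. So $v(m)\leq(\log_2m)\,\kappa$, where $\kappa=v(2)^+$. In particular $v\big(\binom nj\big)\leq n\kappa$. Each of the $n+1$ terms of
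\[
(a+b)^n=\textstyle\sum_j\binom nja^jb^{n-j}
\]
thus has image at most $n\big(\sup(v(a),v(b))+\kappa\big)$ under $v$. Our rule now gives \eqref{eq:triangle}.

\section{End of the proof}

We prove the direct part of theorem~\ref{thm:main}. We may assume that $X$ is complete.

\subsection{}\label{sub:split}
By theorem~\ref{thm:lattice}, \ref{sub:charp} and \ref{sub:char0}, there is an $L^2$-absolute value $v$ on $K$ such that $\ell(t)^2=\sum\|v(a_i)\|^2$ for $t=\diag(a_i)$ in $T$.

Suppose that all the eigenvalues $\lambda_i$ of $g\in G$ belong to $K$. Then $g$ is conjugate in $G$ to $tu$, where $t=\diag(\lambda_i)$ and $u$ is unipotent and commutes with $t$. Either $u$ has finite order, or it is conjugate to $u^2$. In both cases $\ell(u)=0$. By lemma~\ref{lem:drift}, we obtain
\[
\ell(g)^2=\ell(t)^2=\textstyle\sum\|v(\lambda_i)\|^2 .
\]

\subsection{}
For $g\in SL_n(K)$ and $h\in SL_m(K)$, we have
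\begin{equation}\label{eq:additive}
\ell(g\oplus h)^2=\ell(g)^2+\ell(h)^2 .
\end{equation}
Indeed the perfect group $1_n\oplus SL(K)$ commutes with $g$, so it fixes $\vec g$. By lemma~\ref{lem:drift}, the drift of $1_n\oplus h$ is orthogonal to $\vec g$, and the drift of $g\oplus h$ is their sum.

\subsection{}
Let $K'\subset\overline K$ be an extension of $K$ of finite degree $d$. A basis of $K'$ over $K$ defines a homomorphism $SL(K')\to SL(K)$. It takes $W$ into $W$, and each $g\in SL(K)$ to a conjugate of the direct sum of $d$ copies of $g$. Let $SL(K')$ act on $X$ through this homomorphism, and divide the metric by $\sqrt d$. By \eqref{eq:additive}, the translation lengths of the elements of $SL(K)$ are unchanged. So \ref{sub:split} gives an $L^2$-absolute value $v_{K'}$ on $K'$ such that
\begin{equation}\label{eq:finite}
\ell(g)^2=\textstyle\sum\|v_{K'}(\lambda_i)\|^2
\end{equation}
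for every $g\in SL(K)$ whose eigenvalues $\lambda_i$ belong to $K'$.

Every $a\in\overline K{}^\times$ is an eigenvalue of some element of $SL(K)$. By \eqref{eq:finite}, $\|v_{K'}(a)\|$ is therefore bounded for large $K'$. Choose an ultrafilter on the directed set of all $K'$ which contains its final segments. The corresponding ultraproduct of our $L^2$-spaces is a Banach lattice in which $\|f+f'\|^2=\|f\|^2+\|f'\|^2$ whenever $\inf(f,f')=0$. It is thus again an $L^2$-space. The families $(v_{K'}(a))$ define a homomorphism $v$ from $\overline K{}^\times$ to this space. Both \eqref{eq:triangle} and \eqref{eq:finite} pass to the limit. So $v$ is an $L^2$-absolute value on $\overline K$, and $\ell=\ell_v$.\qed

\subsection{}
We close with three things that we have not proved.

$(1)$ We do not classify the actions of a single group $SL_n(K)$. The passage to infinite rank is essential in our proofs, notably in propositions~\ref{prop:flat} and~\ref{prop:minimal}.

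$(2)$ We do not know whether the assumption on $W$ can be removed in characteristic zero. Theorem~\ref{thm:lattice} holds without it, and it is only used to prove \eqref{eq:triangle}.

$(3)$ Corollary~\ref{cor:vectorial} embeds vectorial buildings at infinity, but we do not embed affine buildings or symmetric spaces in $X$ itself. For a single group of rank one, the deformations of hyperbolic spaces studied by Monod and Py \cite{MP} show that the classical translation lengths do not force such an embedding. We also make no claim about the uniqueness of $v$.

\end{document}
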